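\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\numberwithin{equation}{section}

\subjclass[2020]{11F11, 11F30, 11F33}

\title{Sturm Bounds for Modular Forms of Different Levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

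\begin{abstract}
To decide by Sturm's theorem whether two modular forms of weight $k$ and coprime levels $N_1$ and $N_2$ are equal, or congruent, one compares about $kN_1N_2/12$ coefficients. We prove that $O_\eps(k(N_1+N_2)^{1+\eps})$ coefficients suffice for arbitrary forms of square-free levels, where the exponent $1$ is best possible, and also for newforms of arbitrary levels. The bound holds over $\C$, and uniformly modulo all primes not dividing the levels. For congruences among sums of forms of all levels up to $Q$, we replace the exponential bound which comes from Sturm's theorem by a polynomial one.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

A modular form is determined by finitely many of its Fourier coefficients, and many identities and congruences are proved by checking that many terms. One would therefore like to know how many are needed.

For a single level the answer is classical. Let $\psi(N):=N\prod_{p\mid N}(1+1/p)$ be the index of $\Gamma_0(N)$ in $\SL_2(\Z)$. By the valence formula, a nonzero form in $M_k(\Gamma_0(N))$ vanishes at infinity to order at most $k\psi(N)/12$. Sturm \cite{Sturm} proved that the same is true modulo a prime, and a dimension count shows that this is the correct order of magnitude.

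The problem changes when the forms to be compared have different levels, say $N_1$ and $N_2$. The standard procedure is to regard both as forms of level $\lcm(N_1,N_2)$, which gives the bound
\begin{equation}\label{lcmbound}
\frac{k}{12}\,\psi\big(\lcm(N_1,N_2)\big).
\end{equation}
Passage to a common level underlies the criterion of Kraus--Oesterl\'e \cite{KO} for congruences between elliptic curves, and the results of Murty \cite{Murty} on distinguishing modular forms. When $N_1$ and $N_2$ are coprime and both of size $X$, the bound \eqref{lcmbound} is quadratic in $X$. However, the two forms lie in a space of dimension only $O(kX^{1+\eps})$.

For newforms in characteristic zero one may also use Rankin--Selberg $L$-functions. Under the Riemann hypothesis for these functions, a power of $\log X$ coefficients suffices (cf.\ Goldfeld--Hoffstein \cite{GH}). When one of the two forms is held fixed, strong unconditional results follow from the subconvexity theorem of Kowalski--Michel--VanderKam \cite{KMV}. When both levels have size $X$, the convexity bound gives $X^{2+\eps}$, which is no better than \eqref{lcmbound}. Moreover, these methods do not detect congruences.

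This leaves the following question: is the number of coefficients required governed by the product of the levels, or by their sum? In this paper we show that it is the sum, for all forms of square-free level and for all newforms.

\subsection{Main Results}

Throughout, $k\geq 2$ is even, $q:=e^{2\pi i\tau}$, and $a_f(n)$ is the coefficient of $q^n$ in $f$. We write $\lambda$ for a prime of $\overline{\Q}\subset\C$. Forms which appear in a congruence modulo $\lambda$ are understood to have $\lambda$-integral algebraic coefficients.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is an effective constant $C(\eps)$ with the following property. Suppose that $N_1$ and $N_2$ are square-free, that $f_i\in M_k(\Gamma_0(N_i))$ for $i=1,2$, and that
\[
B:=C(\eps)\,k\,(N_1+N_2)^{1+\eps}.
\]
Then the following are true.
\begin{enumerate}
\item If $a_{f_1}(n)=a_{f_2}(n)$ for all $n\leq B$, then $f_1=f_2$.
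\item If $\lambda\nmid N_1N_2$ and $a_{f_1}(n)\equiv a_{f_2}(n)\pmod\lambda$ for all $n\leq B$, then $f_1\equiv f_2\pmod\lambda$.
\end{enumerate}
\end{theorem}

\begin{remark}
The forms need not be eigenforms or cusp forms, and $C(\eps)$ is independent of $\lambda$. The bound is optimal up to the factor $C(\eps)(N_1+N_2)^\eps$ (cf.\ Section~\ref{secExamples}). For coprime levels of comparable size we know of no earlier unconditional bound with an exponent less than $2$.
\end{remark}

\begin{remark}
We prove the theorem for arbitrary levels, at the cost of multiplying $B$ by the part of $\lcm(N_1,N_2)$ which is composed of primes below a constant $y(\eps)$ (cf.\ Theorem~\ref{thm:refined}). This factor is bounded for cube-free levels, for example. We do not know how to remove it for arbitrary forms whose levels are divisible by high powers of small primes.
\end{remark}

For newforms no condition on the levels is needed, and the factor $(N_1+N_2)^\eps$ can be replaced by a power of a logarithm.

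\begin{theorem}\label{thm:new}
Let $N_1$ and $N_2$ be any positive integers, and let $f_i\in M_k(\Gamma_0(N_i))$. Suppose for each $i$ that either $f_i$ is a normalized newform of level $N_i$, or $N_i$ is prime. Then both conclusions of Theorem~\ref{thm:main} hold with
\[
B:=C\,k\,(N_1+N_2)\log^4(N_1+N_2),
\]
where $C$ is an effective absolute constant.
\end{theorem}

\begin{remark}
By modularity \cite{BCDT}, the $L$-series of two non-isogenous elliptic curves over $\Q$ with conductors at most $X$ therefore differ at some index $n\ll X\log^4X$. If they are incongruent modulo a prime at which both curves have good reduction, then this too is visible in the same range. As in Sturm's theorem, all indices $n\leq B$ are compared. We make no claim about the first disagreement among the indices which are prime to the levels.
\end{remark}

It is natural to ask what happens when more than two levels are involved. If all levels up to $Q$ occur in a linear relation, then their least common multiple is exponentially large in $Q$. In characteristic zero this can be avoided, either by the large sieve for cusp forms \cite{DK}, or by taking the modular Wronskian \cite{Mason} of all the conjugates of the forms. The second method is the one which Kayal and Saha \cite{KS} used for sums of square roots of polynomials. Wronskians of linearly independent forms can vanish identically modulo $\lambda$, but a polynomial bound holds nonetheless.

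\begin{theorem}\label{thm:many}
Suppose that $f=f_1+\dots+f_r$, where $f_i\in M_k(\Gamma_0(N_i))$ has $\lambda$-integral coefficients and $\lambda\nmid N_1\cdots N_r$. Let $\mu:=\psi(N_1)+\dots+\psi(N_r)$. There is an effective absolute constant $C$ such that if $a_f(n)\equiv 0\pmod\lambda$ for all
\[
n\leq C\,k\mu^3\log(2k\mu),
\]
then $f\equiv0\pmod\lambda$. In particular, $O(kQ^6\log(2kQ))$ coefficients suffice if all of the levels are at most $Q$.
\end{theorem}

We do not expect the exponent in Theorem~\ref{thm:many} to be optimal.

\subsection{Methods}

The bound \eqref{lcmbound} comes from the norm of $f_1-f_2$. For coprime levels this is the resultant of two polynomials of degrees $\psi(N_1)$ and $\psi(N_2)$. One may view it as a factor of a Vandermonde determinant of size $\psi(N_1)+\psi(N_2)$, whose columns belong to the conjugates of $f_1$ and $f_2$. The size of this determinant is linear in the levels. Its weight is quadratic because its rows involve high powers of the $f_i$.

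We replace these powers by monomials of small degree in the translates $f_i(\tau/r)$, for small integers $r$. If $f_1$ and $f_2$ agree to order $m$, then their translates agree to order $m/r$, so that little is lost. The main point is that such monomials already span the whole field which they generate. To see why, suppose that $f_i$ has order $1/N_i$ at the cusp $0$. Then $f_i(\tau/r)$ has order $1/(rN_i)$ at a suitable cusp, and every residue class modulo $N_i$ is a short sum of reciprocals of small integers.

This last fact is an elementary relative of a question of Erd\H{o}s and Graham, which was answered for prime moduli by Shparlinski \cite{Shp}. The use of translates to produce many independent functions from one modular form appears, for a different purpose, in the work of Calegari--Dimitrov--Tang \cite{CDT}. Our determinant is an interpolation determinant of the kind used by Bombieri--Pila \cite{BP}.

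In Section~\ref{secPrelim} we collect facts about conjugates and translates of modular forms, and we recall a linear analogue of Kneser's addition theorem. In Section~\ref{secFields} we prove the spanning property. Theorems~\ref{thm:main} and \ref{thm:new} are proved in Section~\ref{secProofs}, and Theorem~\ref{thm:many} is proved in Section~\ref{secMany}. Section~\ref{secExamples} contains a lower bound and a numerical example.

\section{Modular Forms and Their Conjugates}\label{secPrelim}

Here we set up notation which treats equalities and congruences together.

\subsection{Reduction Modulo $\lambda$}

For equalities we put $\F:=\C$ and $\ell:=1$, and we let $\calM_w(M):=M_w(\Gamma(M))$. For congruences we let $\calO\subset\overline\Q$ be the valuation ring of $\lambda$, we let $\F$ be its residue field, and we let $\ell$ be the characteristic of $\F$. In this case $\calM_w(M)$ is the space of reductions of those forms in $M_w(\Gamma(M))$ whose coefficients lie in $\calO$. In both cases $\F$ is algebraically closed, and $\calM_w(M)$ is a subspace of $\F[[q^{1/M}]]$. All weights are even, and all levels are prime to $\ell$. We call the elements of $\calM_w(M)$ \emph{forms}, and we write $\ord F$ for the least exponent of $q$ which occurs in $F$.

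By the $q$-expansion principle (cf.\ \cite[VII.3]{DR} and \cite[\S1.6]{Katz}), if $\lambda\nmid M$ and $F\in M_w(\Gamma(M))$ has coefficients in $\calO$, then so does $F|_w\gamma$ for every $\gamma\in\SL_2(\Z)$. Applying this to scalar multiples of $F$, we see that $F\equiv0\pmod\lambda$ implies $F|_w\gamma\equiv0\pmod\lambda$. Hence in both cases $\SL_2(\Z/M\Z)$ acts on $\calM_w(M)$, compatibly with products. We denote this action by $F|\gamma$, and we let $S:=\sm0{-1}10$ and $T:=\sm1101$.

We use Sturm's theorem in the following form.

\begin{lemma}\label{lem:avg}
If $F\in\calM_w(M)$ is nonzero, then the average of $\ord(F|\gamma)$ over $\gamma\in\SL_2(\Z/M\Z)$ is at most $w/12$.
\end{lemma}

\begin{proof}
The product of the $F|\gamma$ is nonzero, and it comes from a form of level one and weight $w\cdot\#\SL_2(\Z/M\Z)$. Its order is at most one twelfth of its weight \cite{Sturm}.
\end{proof}

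\subsection{Translates}

For a positive integer $r$ prime to $\ell$ we let
\[
(\rho_rF)(\tau):=F(\tau/r).
\]
Then $\rho_r$ maps $\calM_w(M)$ to $\calM_w(Mr)$, and it divides orders by $r$. If $\gamma=\sm abcd\in\SL_2(\Z)$ and $r\mid b$, then
\begin{equation}\label{conj}
(\rho_rF)|\gamma=\rho_r\big(F|\gamma^{(r)}\big),\qquad\text{where}\quad \gamma^{(r)}:=\begin{pmatrix}a&b/r\\ rc&d\end{pmatrix}.
\end{equation}
In the next lemma $r$ need not be prime to $N$.

\begin{lemma}\label{lem:translate}
If $F$ is a form fixed by $\Gamma_0(N)$ and $\gamma\in\Gamma_0(N)$, then
\[
\ord\big((\rho_rF)|\gamma\big)\geq\frac{\ord F}{r}.
\]
\end{lemma}

\begin{proof}
Write $\sm100r\gamma=\gamma'\sm ab0d$, with $\gamma'\in\SL_2(\Z)$ and $a,d>0$, so that $ad=r$. If $c$ is the lower left entry of $\gamma$, then that of $\gamma'$ is $rc/a=dc$. Therefore $\gamma'\in\Gamma_0(N)$, and $(\rho_rF)|\gamma=a^wF\big((a\tau+b)/d\big)$, where $w$ is the weight of $F$. This form has order $(a/d)\ord F$.
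\end{proof}

\subsection{Two Algebraic Lemmas}

For $e\mid n$ we let $G_0(e)$ be the subgroup of $G:=\SL_2(\Z/n\Z)$ consisting of the matrices whose lower left entry is divisible by $e$. It has index $\psi(e)$.

\begin{lemma}\label{lem:gen}
The group $G_0(e)$ is generated by $G_0(n)$ and $\sm10e1$.
\end{lemma}

\begin{proof}
By the Chinese remainder theorem we may suppose that $n$ is a power of a prime $p$. If $e=1$, then we have all elementary matrices. If $p\mid e$ and $\sm abcd\in G_0(e)$, then $a$ is a unit and $\sm abcd=\sm10{c/a}1\sm ab0{1/a}$.
\end{proof}

If $A$ and $B$ are subspaces of a field extension of $K$, then $AB$ denotes the span of all products $ab$. Hou, Leung and Xiang \cite{HLX} proved that if $E/K$ is finite and separable, and $A$ and $B$ are nonzero $K$-subspaces of $E$, then
\begin{equation}\label{kneser}
\dim AB\geq\dim A+\dim B-\dim\{x\in E\ :\ xAB\subseteq AB\}.
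\end{equation}

\begin{lemma}\label{lem:kneser}
Let $E/K$ be finite and separable, and let $V\subseteq E$ be a $K$-subspace containing $1$. If $j\geq2[E:K]/\dim V$, then $V^j$ is the field $K(V)$.
\end{lemma}

\begin{proof}
Suppose that $V^j\neq K(V)$, and let $2\leq i\leq j$. The stabilizer $E_i:=\{x:xV^i\subseteq V^i\}$ is a field. It does not contain $V$, since otherwise $V^i=K(V)$. As $1\in V$, it follows that $\dim VE_i\geq2\dim E_i$. We apply \eqref{kneser} to $V^{i-1}E_i$ and $VE_i$, whose product is $V^i$, and we obtain $\dim V^i\geq\dim V^{i-1}+\frac12\dim V$. Hence $\dim V^j\geq\frac{j+1}2\dim V>[E:K]$, which is impossible.
\end{proof}

\section{Fields Generated by Translates}\label{secFields}

Here we show that monomials of small degree in small translates of a form span a field.

\subsection{The Setting}\label{setting}

Let $N_1$ and $N_2$ be prime to $\ell$, and let $\Pi$ be a finite set of primes which do not divide $\ell$. We let $P$ be their product, and we call a positive integer a \emph{$\Pi$-number} if all of its prime factors lie in $\Pi$. Write
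\[
N:=\lcm(N_1,N_2)=N_\Pi\cdot n,
\]
where $N_\Pi$ is a $\Pi$-number and $\gcd(n,P)=1$, and let $n_i:=\gcd(N_i,n)$.

We consider forms of level $P^an$, with $a$ arbitrary. The group $G=\SL_2(\Z/n\Z)$ acts on them through lifts to $\SL_2(\Z)$ which are congruent to the identity modulo a sufficiently high power of $P$. Until the end of Section~\ref{secProofs}, the matrix $S$ is understood to act as an element of $G$. Let $L$ be the field of quotients of two such forms of equal weight, and let
\[
K:=L^G,\qquad L(e):=L^{G_0(e)}\quad(e\mid n).
\]
Then $L/K$ is Galois, with group a quotient of $G$, and $[L(e):K]\leq\psi(e)$. The exponents in the $q$-expansion of an element of $K$ lie in $\Z[1/P]$, and $K$ contains all of the functions $\rho_{P^a}(E_4^3/\Delta)$.

Let $r$ be a $\Pi$-number. Then \eqref{conj} holds for $\gamma\in G$, where $b/r$ is now computed modulo $n$. Consequently $\rho_r$ is an endomorphism of $L$ which preserves $K$ and each $L(e)$. Since $S^{(r)}=\sm{1/r}00rS$, we also have
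\begin{equation}\label{cusp}
(\rho_rx)|S=\rho_r(x|S)\qquad\text{for all }x\in L(n).
\end{equation}

For the rest of this section, $f$ is a form of weight $k$ which is fixed by $\Gamma_0(N_1)$. Everything applies equally well to $N_2$. Let $\omega:=E_6/E_4$. This quotient has weight $2$ and level one, and its expansion is a unit in $\F[[q]]$. For each $\Pi$-number $r$ we put
\[
u_r:=(\rho_rf)/\omega^{k/2}\in L(n_1).
\]
If $s$ is also a $\Pi$-number, then $\rho_su_r\in K^\times u_{rs}$. We let $V(D,R)$ be the $K$-span of the monomials of degree at most $D$ in the $u_r$ with $r\leq R$. Thus
\[
V(D,R)V(D',R)=V(D+D',R)\qquad\text{and}\qquad\rho_sV(D,R)\subseteq V(D,sR).
\]

If $x\in L(n_1)$, then the exponents of $x|S$ lie in $n_1^{-1}\Z[1/P]$. The \emph{class} of such an exponent is its image in the $\Z[1/P]$-module
\[
\mathcal C:=n_1^{-1}\Z[1/P]\big/\Z[1/P],
\]
which is cyclic of order $n_1$. The class of a nonzero $x\in L(n_1)$ is the class of $\ord(x|S)$. Nonzero elements of $K$ have class $0$, and so elements with distinct classes are linearly independent over $K$. We let $A(D,R)\subseteq\mathcal C$ be the set of classes of the nonzero elements of $V(D,R)$. It contains $0$, and by \eqref{cusp} we have
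\begin{equation}\label{rules}
A(D,R)+A(D',R)\subseteq A(D+D',R)\qquad\text{and}\qquad s^{-1}A(D,R)\subseteq A(D,sR).
\end{equation}

Finally, we say that $f$ is \emph{$(D,R)$-saturated} if $A(D,R)$ contains a subgroup $H$ of $\mathcal C$ which contains the class of every exponent of $u_1|S$. This property is preserved when $D$ and $R$ are increased.

\subsection{Saturated Forms}

The reason for this definition is the following.

\begin{proposition}\label{prop:field}
Suppose that $f$ is $(D,R)$-saturated, with $D\geq1$. If $j\geq2\psi(n_1)/n_1$ is an integer, then $V(jD,R)$ is a field.
\end{proposition}

\begin{proof}
Let $e\mid n_1$ be the order of $H$. The exponents of $u_1|S$ lie in $e^{-1}\Z[1/P]$, and so $u_1|S$ is fixed by $T^e\in G$. Hence $u_1$ is fixed by $\sm10e1$, and Lemma~\ref{lem:gen} gives $u_1\in L(e)$. It follows that every $u_r$ lies in $L(e)$. Therefore $V(D,R)$ is a subspace of $L(e)$ which contains $1$ and has dimension at least $e$. Since $[L(e):K]/e\leq\psi(e)/e\leq\psi(n_1)/n_1$, the claim follows from Lemma~\ref{lem:kneser}.
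\end{proof}

We reach saturation by alternating two steps. The first produces one new class.

\begin{lemma}\label{lem:escape}
Suppose that $A(D,R)$ contains a subgroup $H$, and that some exponent of $u_1|S$ has its class outside $H$. Then $A(D+1,R)$ is not contained in $H$.
\end{lemma}

\begin{proof}
Choose $b_1=1,b_2,\dots,b_h\in V(D,R)$ whose classes are the distinct elements of $H$. In this proof we identify $x\in L(n_1)$ with the expansion of $x|S$. For large $a$, the $b_i$ and $u_1$ lie in $\Lambda:=\F((q^{1/(P^an_1)}))$. Put
\[
\widehat K:=\F((q^{1/P^a}))\qquad\text{and}\qquad\widehat B:=\widehat Kb_1+\dots+\widehat Kb_h.
\]
Every nonzero element of $\widehat B$ has its class in $H$. Moreover, $K\cap\widehat K$ is dense in $\widehat K$, because it is a field which contains $\F$ and the uniformizer $\rho_{P^a}(\Delta/E_4^3)$.

Assume that $A(D+1,R)\subseteq H$. We claim that $u_1b_i\in\widehat B$ for every $i$. If not, then since $\widehat B$ is closed in $\Lambda$, we can choose $x_1,\dots,x_h\in\widehat K$ for which the order of
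\[
z:=u_1b_i-(x_1b_1+\dots+x_hb_h)
\]
is maximal. The class of $z$ is not in $H$, for otherwise its leading term could be cancelled by a $\widehat K$-multiple of one of $b_1,\dots,b_h$. Replacing $x_1,\dots,x_h$ by sufficiently close elements of $K\cap\widehat K$ does not change the order of $z$. This gives an element of $V(D+1,R)$ with its class outside $H$, contrary to our assumption.

Hence $u_1\widehat B\subseteq\widehat B$, and so the field $\widehat K[u_1]$ is contained in $\widehat B$. Now $\Lambda/\widehat K$ is a cyclic Kummer extension of degree $n_1$, so that $\widehat K[u_1]=\F((q^{1/(P^ad)}))$ for some $d\mid n_1$. The class of $1/(P^ad)$ therefore lies in $H$, and so do the classes of all exponents of $u_1|S$. This is a contradiction.
\end{proof}

The second step passes from one class to the group which it generates.

\begin{lemma}\label{lem:recip}
Suppose that $A(D,R)$ contains a subgroup $H$, and that $c\in A(D+1,R)$ has order $J$ in $\mathcal C/H$. Let $s_1,\dots,s_t$, where $t\geq1$, be pairwise coprime $\Pi$-numbers with $s_1\cdots s_t\geq J$. Then $A(D',R')$ contains $H+\Z c$, where
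\[
D':=D+(D+1)(s_1+\dots+s_t)\qquad\text{and}\qquad R':=R\max_is_i.
\]
\end{lemma}

\begin{proof}
Let $0\leq v<J$. By partial fractions there are integers $0\leq a_i<s_i$ for which
\[
b:=\sum_{i=1}^t\frac{a_i}{s_i}-\frac v{s_1\cdots s_t}
\]
is an integer. We have $-1<b<t$. Therefore $a_0:=t-b$ satisfies $1\leq a_0\leq t$, and
\[
\Big(t+\frac v{s_1\cdots s_t}\Big)c=a_0c+\sum_{i=1}^ta_i\,s_i^{-1}c.
\]
By \eqref{rules}, the right hand side is a sum of at most $t+\sum(s_i-1)=\sum s_i$ elements of $A(D+1,R')$. Since $s_1\cdots s_t$ is prime to $J$, the left hand side runs through all of the cosets of $H$ in $H+\Z c$ as $v$ varies. A second application of \eqref{rules} completes the proof.
\end{proof}

\begin{proposition}\label{prop:sat}
Let $t\geq1$, let $p_*$ be the $(t+1)$-st prime, and let $y:=(2tp_*^2)^t$. If $\Pi$ is the set of all primes $p\leq y$ with $p\nmid\ell$, then $f$ is $(D,R)$-saturated for some integers $D\geq0$ and $R\geq1$ with
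\[
(D+1)R\leq n_1^{3/t}.
\]
\end{proposition}

\begin{proof}
We construct triples $(H,D,R)$, where $H\subseteq A(D,R)$ is a subgroup and $(D+1)R\leq(\#H)^{3/t}$. We begin with $(\{0\},0,1)$. If $H$ contains the classes of all exponents of $u_1|S$, then we are done.

Otherwise Lemma~\ref{lem:escape} gives some $c\in A(D+1,R)$ of order $J>1$ in $\mathcal C/H$. As $J\mid n_1$, we have $J>y$. Choose distinct primes $p_1,\dots,p_t\leq p_*$ in $\Pi$, and let $s_i$ be the least power of $p_i$ which is at least $J^{1/t}$. Then $s_i\leq p_*J^{1/t}$. Lemma~\ref{lem:recip} gives a subgroup $H'\subseteq A(D',R')$ of order $J\cdot\#H$, and we have
\[
\frac{(D'+1)R'}{(D+1)R}=(1+s_1+\dots+s_t)\max_is_i\leq2tp_*^2J^{2/t}\leq J^{3/t}.
\]
Thus $(H',D',R')$ is another such triple. The process stops because $\mathcal C$ is finite.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and \ref{thm:new}}\label{secProofs}

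We keep the notation of Section~\ref{setting}, and we let $f_1$ and $f_2$ be forms of weight $k$ which are fixed by $\Gamma_0(N_1)$ and $\Gamma_0(N_2)$ respectively. The following statement contains Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:refined}
For every $\eps>0$ there are effective constants $y=y(\eps)$ and $C_1(\eps)$ such that if $f_1\neq f_2$, then
\[
\ord(f_1-f_2)\leq C_1(\eps)\,k\,N_y\,(N_1+N_2)^{1+\eps},
\]
where $N_y$ is the largest divisor of $\lcm(N_1,N_2)$ which has no prime factor greater than $y$.
\end{theorem}

In Section~\ref{secDet} we bound $\ord(f_1-f_2)$ in terms of the saturation parameters, and in Section~\ref{secEnd} we choose these parameters.

\subsection{The Determinant}\label{secDet}

\begin{proposition}\label{prop:det}
Suppose that $f_1\neq f_2$ are both $(D,R)$-saturated, with $D\geq1$. Let $j$ be an integer with $j\geq2\psi(n_i)/n_i$ for $i=1,2$. Then
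\[
\ord(f_1-f_2)\leq\frac k{12}\,\psi(N_\Pi)\,R\,(2jD+1)\big(\psi(n_1)+\psi(n_2)\big).
\]
\end{proposition}

\begin{proof}
Let $m:=\ord(f_1-f_2)$. We consider polynomials over $K$ in variables $X_r$ which are indexed by the $\Pi$-numbers $r\leq R$. Let $\mathbf u=(u_r)$ and $\mathbf u'=(u_r')$ be the tuples attached to $f_1$ and $f_2$. By Proposition~\ref{prop:field}, the values of the polynomials of degree at most $jD$ at $\mathbf u$ fill the field $E:=K(\mathbf u)$, and their values at $\mathbf u'$ fill $E':=K(\mathbf u')$. We distinguish two cases.

\smallskip
\noindent\emph{Case 1. Every polynomial of degree at most $jD+1$ which vanishes at $\mathbf u$ also vanishes at $\mathbf u'$.}

Choose monomials $b_1=1,b_2,\dots,b_d$ of degree at most $jD$ whose values at $\mathbf u$ form a basis of $E/K$. Let $(h_{ab})$ be the matrix of multiplication by $u_1$ in this basis. The polynomials $X_1b_a-\sum_{b}h_{ab}b_b$ vanish at $\mathbf u$, and hence at $\mathbf u'$. Since $b_1(\mathbf u')\neq0$, it follows that $u_1'$ is an eigenvalue of $(h_{ab})$. Thus $u_1'$ is a conjugate of $u_1$ over $K$, which means that $f_2=f_1|\delta$ for some $\delta\in G$.

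The kernel of $G\to\SL_2(\Z/n_2\Z)$ is a normal subgroup which fixes $f_2$, and so it fixes $f_1$. By Lemma~\ref{lem:gen}, $f_1$ is then fixed by $G_0(n_2)$. Hence $f_1-f_2$ is fixed by $\Gamma_0(N_\Pi n_2)$. Lemma~\ref{lem:avg} gives $m\leq k\psi(N_\Pi)\psi(n_2)/12$, which is more than we need.

\smallskip
\noindent\emph{Case 2. Some polynomial of degree at most $jD+1$ vanishes at $\mathbf u$ but not at $\mathbf u'$.}

Consider evaluation at $(\mathbf u,\mathbf u')$, as a map from the polynomials of degree at most $2jD+1$ to $E\times E'$. Multiplying the given polynomial by those of degree at most $jD$, we see that the image contains $0\times E'$. The image also projects onto $E$, and so the map is surjective. Let
\[
d:=[E:K]+[E':K]\leq\psi(n_1)+\psi(n_2),
\]
and choose monomials $M_1,\dots,M_d$ of degree at most $2jD+1$ whose images form a basis of $E\times E'$ over $K$.

Write $M_a(f_i)$ for the form of weight $k\deg M_a$ which is obtained by substituting $\rho_rf_i$ for $X_r$. Let $\mathcal D,\mathcal D'\subset G$ be sets of representatives, both containing the identity, for the $K$-embeddings of $E$ and $E'$ into $L$. Define the $d\times d$ determinant
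\[
\Phi:=\det\Big(\big(M_a(f_1)|\delta\big)_{\delta\in\mathcal D}\ \ \big(M_a(f_2)|\delta\big)_{\delta\in\mathcal D'}\Big)_{1\leq a\leq d}.
\]
This is a form of weight at most $d(2jD+1)k$. Up to a power of $\omega$, it is the determinant formed from a basis of the \'etale $K$-algebra $E\times E'$ and its $d$ homomorphisms to $L$. Therefore $\Phi\neq0$. The group $G$ permutes the columns, and so it fixes $\Phi$ up to sign.

Let $\gamma\in\Gamma_0(N_\Pi)$. Choose $\gamma_1\in\SL_2(\Z)$ which is congruent to $\gamma$ modulo a high power of $P$ and to the identity modulo $n$. Then $\gamma_1\in\Gamma_0(N)$ and $\Phi|\gamma=\pm\Phi|\gamma_1$. Lemma~\ref{lem:translate}, applied to $f_1-f_2$, shows that
\[
(\rho_rf_1)|\gamma_1=(\rho_rf_2)|\gamma_1+O(q^{m/R})\qquad\text{for all $\Pi$-numbers }r\leq R.
\]
Hence the two columns of $\Phi|\gamma_1$ which belong to $\delta=1$ differ by $O(q^{m/R})$. All entries have non-negative order, and so $\ord(\Phi|\gamma)\geq m/R$. Since $\Gamma_0(N_\Pi)$ has index $\psi(N_\Pi)$, Lemma~\ref{lem:avg} now gives
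\[
\frac m{R\,\psi(N_\Pi)}\leq\frac{d(2jD+1)k}{12}.\qedhere
\]
\end{proof}

\subsection{Proofs}\label{secEnd}

We put $X:=N_1+N_2\geq2$. We use the standard estimate $\psi(M)/M\ll\log\log(3M)$, which implies that $\psi(M)/M\ll(\log X)^{1/2}$ for $M\leq X$. In particular, we may always take $j\ll(\log X)^{1/2}$ in Proposition~\ref{prop:det}, and we have $\psi(n_1)+\psi(n_2)\ll X(\log X)^{1/2}$.

\begin{proof}[Proof of Theorems~\ref{thm:refined} and \ref{thm:main}]
Let $t:=\lceil7/\eps\rceil$, and take $y$ and $\Pi$ as in Proposition~\ref{prop:sat}. The levels are prime to $\ell$, so that $N_\Pi=N_y$ and $\psi(N_\Pi)\ll_\eps N_y$. By Proposition~\ref{prop:sat}, both forms are $(D,R)$-saturated with $D=R=\lfloor X^{3/t}\rfloor$. Proposition~\ref{prop:det} then gives
\[
\ord(f_1-f_2)\ll_\eps k\,N_y\,X^{1+6/t}\log X\ll_\eps k\,N_y\,X^{1+\eps}.
\]
This proves Theorem~\ref{thm:refined}. If $N_1$ and $N_2$ are square-free, then $N_y\leq\prod_{p\leq y}p$. The two parts of Theorem~\ref{thm:main} are the two choices of $\F$.
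\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:new}]
Let $\Pi$ be the set of primes $p\leq c_0\log X$ which do not divide $\ell N$. By Chebyshev's estimate and the inequality $N\leq X^2$, we have $P\geq X$ if $c_0$ is a sufficiently large absolute constant. With this choice $N_\Pi=1$ and $n_i=N_i$. We claim that both forms are $(D,R)$-saturated for
\[
D:=\sum_{p\in\Pi}p\ll\log^2X\qquad\text{and}\qquad R:=\max_{p\in\Pi}p\ll\log X.
\]
By symmetry it is enough to treat $f_1$.

If $f_1$ comes from a normalized newform, then $f_1|S=\pm N_1^{-k/2}f_1(\tau/N_1)$ by Atkin--Lehner theory \cite{AL}. This has order $1/N_1$, also modulo $\lambda$, and so $A(1,1)$ contains a generator of $\mathcal C$. Suppose instead that $N_1$ is prime. If all exponents of $u_1|S$ have class $0$, then the claim holds with $H=\{0\}$. If not, then Lemma~\ref{lem:escape} shows that $A(1,1)$ contains a nonzero class, which is again a generator. Given a generator in $A(1,1)$, we apply Lemma~\ref{lem:recip} to the subgroup $\{0\}\subseteq A(0,1)$, taking the $s_i$ to be the primes in $\Pi$. We find that $A(D,R)=\mathcal C$, and this proves the claim.

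If $f_1\neq f_2$, then Proposition~\ref{prop:det} now gives $\ord(f_1-f_2)\ll kX\log^4X$.
\end{proof}

\section{Proof of Theorem~\ref{thm:many}}\label{secMany}

A linear relation among three or more forms is not inherited by monomials in their translates. We therefore use a determinant whose rows are linear in a single translate.

We work modulo $\lambda$, and we suppose that $f\neq0$. Let $N:=\lcm(N_1,\dots,N_r)$, and let $W\subseteq\calM_k(N)$ be the span of all $f_i|\gamma$ with $\gamma\in\SL_2(\Z)$. Then $f\in W$ and $d:=\dim W\leq\mu$. Choose a basis $F_1,\dots,F_d$ of $W$ with orders
\[
0\leq\xi_1<\dots<\xi_d=:\Xi.
\]
Since $\ord f\leq\Xi$, it suffices to bound $\Xi$.

Each $\xi_j$ lies in $N_i^{-1}\Z$ for some $i$, and so the numerators of the differences $\xi_j-\xi_{j'}$ have absolute value at most $\mu^2\Xi$. By Chebyshev's estimate there is a prime $R\neq\ell$, which divides none of the numerators with $j\neq j'$, such that
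\begin{equation}\label{sizeR}
2\mu<R\ll\mu^2\log\big(2\mu(\Xi+1)\big).
\end{equation}
In particular $R\nmid N$, and the integers $N\xi_j$ are distinct modulo $R$. Let
\[
\Phi:=\det\big((\rho_RF_j)|T^{Ni}\big)_{0\leq i<d,\ 1\leq j\leq d}\in\calM_{dk}(NR).
\]
The coefficient of $q^{(\xi_1+\dots+\xi_d)/R}$ in $\Phi$ is a nonzero multiple of the Vandermonde determinant of the $R$-th roots of unity $e^{2\pi\sqrt{-1}N\xi_j/R}$. These are distinct in $\F$, and so $\Phi\neq0$.

By \eqref{conj}, a matrix which is congruent to the identity modulo $R$ acts on $\rho_RW$ by an invertible linear map. Modulo $NR$ it commutes with $T^N$, and so it multiplies $\Phi$ by a nonzero constant. The average in Lemma~\ref{lem:avg} may therefore be taken over $\gamma\in\SL_2(\Z/R\Z)$, lifted so as to be congruent to the identity modulo $N$.

Suppose that $\gamma_1=\sm\alpha\beta**$ is congruent to the identity modulo $N$ and that $R\nmid\alpha$. Choose $b\equiv0\pmod N$ with $\alpha b\equiv\beta\pmod R$. Then \eqref{conj} applies to $\gamma_1T^{-b}$, and $(\gamma_1T^{-b})^{(R)}\in\Gamma(N)$. Hence $(\rho_RF_d)|\gamma_1=(\rho_RF_d)|T^b$, which has order $\Xi/R$.

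For each $i$, the proportion of $\gamma$ for which $R$ divides the upper left entry of $T^{Ni}\gamma$ is $1/(R+1)$. Since $d/(R+1)<1/2$, for at least half of all $\gamma$ the entire last column of $\Phi|\gamma$ has order $\Xi/R$. Lemma~\ref{lem:avg} gives $\Xi/(2R)\leq dk/12$. Combining this with \eqref{sizeR}, we obtain
\[
\Xi\ll k\mu^3\log\big(2\mu(\Xi+1)\big),
\]
and hence $\Xi\ll k\mu^3\log(2k\mu)$. Finally, if all of the levels are at most $Q$, then we may add together the forms of equal level, after which $\mu\leq\sum_{M\leq Q}\psi(M)\ll Q^2$. This completes the proof. \qed

\section{Examples}\label{secExamples}

\subsection{A Lower Bound}

If $d=\dim M_k(\Gamma_0(N_1))$, then linear algebra gives a nonzero form $f_1$ in this space with $\ord f_1\geq d-1$. By the dimension formula we have $d\gg kN_1$. Taking $N_1\geq N_2$ and $f_2=0$, we see that the bound in Theorem~\ref{thm:main} cannot be replaced by any function which is $o(k(N_1+N_2))$.

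\subsection{Two Prime Levels}

Proposition~\ref{prop:det} has no hidden constants. Let $\Pi$ consist of the ten primes up to $29$. Their sum is $129$, and their product is $P=6469693230$. Suppose that $N_1$ and $N_2$ are distinct primes with $29<N_i\leq P$, and that we work over $\C$ or modulo a prime $\lambda\nmid PN_1N_2$. As in the proof of Theorem~\ref{thm:new}, any forms of these levels are $(129,29)$-saturated, and we may take $j=3$. Since $29\cdot(2\cdot3\cdot129+1)=22475$, distinct forms satisfy
\[
\ord(f_1-f_2)\leq\frac k{12}\cdot22475\,(N_1+N_2+2).
\]
This is smaller than \eqref{lcmbound} once both primes exceed $45000$. For primes near $10^9$ it is smaller by a factor of more than $20000$.

\end{document}
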